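# Flat edges in planar first-passage percolation come only from oriented percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all flat edges of the limit shape in planar first-passage percolation with i.i.d. weights. The time constant can be linear on a cone only if it equals the trivial bound given by the smallest possible weights. For the undirected model this holds for every law for which the shape theorem holds, with or without atoms. In particular, the limit shape is strictly convex for every such continuous law. The same proof covers directed models with $2+\beta$ moments, including the corner growth model and the model associated with batch queues in tandem.

## 1. Results

We consider two models on $\mathbb Z^2$. In both, $\beta>0$ is arbitrary.

**(U)** Paths are nearest-neighbour paths. The edge weights $\tau\ge0$ are i.i.d., with $\mathbb P(\tau=0)<1/2$ and $\mathbb E\tau^\beta<\infty$. Put $\mathbb K=\mathbb R^2$.

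**(D)** Paths take steps $e_1,e_2$. The pairs $(\tau(x,x+e_1),\tau(x,x+e_2))$ are i.i.d. and real-valued, with a finite moment of order $2+\beta$. The two entries may be dependent or constant. Put $\mathbb K=[0,\infty)^2$.

The moment condition in (U) is weaker than the necessary and sufficient condition for the shape theorem [CD].

Let $\tau(\pi)$ be the weight of a path and $T(x,y)$ the least weight of a path from $x$ to $y$. The limit in probability $\mu(x)=\lim T(0,kx)/k$ extends to a continuous, convex, homogeneous function on $\mathbb K$. In (U) it is a norm, and its unit ball is the limit shape.

Writing $\tau_{\min}$ for essential infima, we have $\mu\ge\mu_0$, where
$$\mu_0(x)=\tau_{\min}\|x\|_1\ \text{ in (U)},\qquad \mu_0(x)=\tau^{(1)}_{\min}x_1+\tau^{(2)}_{\min}x_2\ \text{ in (D)}.$$

**Theorem.** *In either model, let $u,v\in\mathbb K$ be linearly independent. If $\mu(u+v)=\mu(u)+\mu(v)$, then $\mu=\mu_0$ on the cone spanned by $u$ and $v$.*

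**Corollary.**

1. *In (U), the limit shape is strictly convex unless $\tau_{\min}>0$ and $\mathbb P(\tau=\tau_{\min})$ exceeds the oriented bond percolation threshold. In that case its only flat edges are the four Durrett–Liggett edges.*
2. *In the corner growth model with i.i.d. vertex weights $\omega$ having $2+\beta$ moments, the shape function $g$ is strictly concave outside the percolation cone $\{g(x)=(\operatorname{ess\,sup}\omega)(x_1+x_2)\}$.*
3. *In the model of [M2, §5], let the service batches $S$ have any nonconstant law with $2+\beta$ moments. Then the time constant $\varphi(x)$ is strictly convex wherever $\varphi(x)>x\operatorname{ess\,inf}S$. Its Legendre transform $h(\lambda)=\sup_{x\ge0}(\lambda x-\varphi(x))$ is $C^1$ on $(\operatorname{ess\,inf}S,\mathbb ES)$.*

In [M2], $h(\lambda)$ is the mean queue length per station in a long tandem with arrival rate $\lambda$.

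*Proof of the Corollary.* (1) If $\tau_{\min}=0$, then $\mu>\mu_0$ off the origin. Otherwise, by [DL, Ma], the set $\{\mu=\mu_0\}$ has interior exactly when the minimal edges are supercritical for oriented percolation, and it then consists of the four percolation cones. Truncating the weights reduces this fact to bounded laws.

(2) Give both edges out of $x$ the weight $-\omega_x$.

(3) Use the pair $(S,0)$, so that $\varphi(x)=\mu(x,1)$ and $\varphi(x)/x\to\mathbb ES$. For the stated $\lambda$ the supremum is attained, and by the Theorem the maximiser is unique. ∎

### Previous results

Martin [M2], extending work of Seppäläinen and O'Connell, computed the time constant of the queueing model for Bernoulli–geometric weights. For general weights, strict convexity has been a central conjecture of the subject; see [ADH].

In 2026 OpenAI [O] proved strict convexity in (U) for exponential weights, and differentiability for Gamma weights. Janjigian, Rassoul-Agha and Seppäläinen [JRS1] proved differentiability for the general corner growth model. They announce a paper in preparation on its strict concavity, stated for atomless weights in [JRS2, Remark 3.3]. The paper [JRS2] also mentions a later improvement of [O], which I have not seen.

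The contribution here is the complete classification, for undirected and directed models, with no regularity assumption on the law. It includes discrete laws such as Bernoulli weights, and it excludes further flat edges outside a percolation cone. It gives no quantitative curvature bound.

### Method

The overall plan is the one described in the introduction of [O]. One measures paths by a nonnegative cocycle defect, localises the cocycle and controls shortcuts. A geodesic aimed at an end of the flat edge then yields improved paths, with a spare path used across failures.

In [O] a fixed contraction is played against a constant lower bound. Here the contraction factor is *arbitrarily small at a fixed ratio of scales* (Lemma 10). A polynomial lower bound therefore suffices, and a local surgery gives one whenever $\mu>\mu_0$ (Lemma 6). Our potentials need no integrability (Lemma 5), and shortcuts are controlled using all larger scales at once (Lemma 7). No result of [O, JRS1, JRS2] is used.

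## 2. Passage-time estimates

In this section $|\cdot|$ is any norm in which lattice steps have length at most 1, and $Q(p,n)=\{x:|x-p|\le n\}$. The *weights in* a set are the pairs $(\tau(x,x+e_1),\tau(x,x+e_2))$ with $x$ in that set. Constants $c,C$ never depend on the scales, which are always large.

**Lemma 1** (greedy lattice animals [M1]). *Let $(\xi_p)_{p\in\mathbb Z^2}$ be nonnegative, with $\mathbb P(\xi_p>y)\le F(y)$. Suppose that variables at mutual distance at least $k$ are independent. Then the maximum of $\sum_{p\in A}\xi_p$ over connected sets $A\ni0$ of size $N$ has mean at most $Ck^2N\int_0^\infty\sqrt{F(y)}\,dy$.*

The i.i.d. case is in [M1]. The general case follows by splitting into $k^2$ sublattices and using stochastic domination.

In (D) put $x^*=x$. In (U) call an edge *open* if $\tau\le M_0$, where $\mathbb P(\tau\le M_0)>1/2$. Let $x^*$ be the nearest vertex to $x$ in the infinite open cluster. All ties are broken in a translation-covariant way. Set
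$$m(x)=\mathbb E\,T(0^*,x^*).$$
Then $m$ is subadditive, $m\ge\mu$, and $T(0^*,(kx)^*)/k\to\mu(x)$ almost surely and in mean.

In (U) we use two standard facts [K, Proposition 5.8], [AP, CT].

* With probability at least $1-Ce^{-cj}$, every self-avoiding path of $j$ edges from a given vertex has $\sum(\tau\wedge1)\ge cj$.
* For $y\ge C|x|$, each of $|0^*|$, $T(0^*,x^*)$ and the length of a geodesic from $0^*$ to $x^*$ exceeds $y$ with probability at most $Ce^{-cy}$.

The *$n$-skeleton* $y_0,\dots,y_J$ of a path starts at its first vertex. The point $y_{j+1}$ is the first vertex after $y_j$ at distance at least $n$ from $y_j$, or the last vertex if there is none. Write $\Delta_j=y_{j+1}-y_j$.

**Lemma 2.** *There is $\eta\in(0,1/4]$ with the following properties.*

(a) *$\mathbb E\max\,(m(y-x)-T(x,y))^+\le Cn^{1-\eta}$, where the maximum is over $x,y\in Q(0,n)$ with $y-x\in\mathbb K$.*

(b) *Fix $K$ and let $n\le|x|\le n^K$. The $n$-skeleton of a geodesic from $0^*$ to $x^*$ satisfies*
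$$\mathbb EJ\le C|x|/n,\qquad \mathbb E\sum_jm(\Delta_j)\le m(x)+C|x|n^{-\eta}.$$
*With probability tending to 1, every box of radius $n$ contains at most $C$ skeleton points.*

(c) $m(x)\le\mu(x)+C|x|^{1-\eta}$.

*Proof.* Clip the weights to $[-n^{1/10},n^{1/10}]$ and mark the resulting quantities with a hat.

*Parts (a) and (b) in (D).* By Lemma 1, the largest total change of the weights on a connected set of $N$ vertices containing $0$ has mean at most $CNn^{-c}$. In particular $|m(z)-\hat m(z)|\le C|z|n^{-c}$.

For $p\in n\mathbb Z^2$, let $\xi_p$ be the maximum of $(\hat m(y-x)-\hat T(x,y))^+$ over $x,y\in Q(p,3n)$. A path uses one edge from each antidiagonal, so Azuma's inequality gives $\mathbb P(\xi_p>n^{3/4})\le e^{-n^c}$. Also $\xi_p\le Cn^{11/10}$. This proves (a).

Directedness gives the bounds on $J$ and on the number of skeleton points in a box. Lemma 1 then bounds the mean sum of the $\xi_p$ along the skeleton by $C|x|n^{-1/4}$. This proves (b).

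*Parts (a) and (b) in (U).* Outside an event of probability $e^{-n^c}$, the following hold throughout $Q(0,n^{K+2})$.

* Each $x^*$ is within $n^{1/30}$ of $x$, and each edge is surrounded by an open circuit within that distance.
* Each self-avoiding path of $j\ge n$ edges has clipped weight at least $cj$.
* For $|x-y|\le4n$, the time $\hat T(x,y)$ is within $n^{7/10}$ of a deterministic number.

For the third statement, the second lets us restrict to paths of $Cn^{11/10}$ edges. Talagrand's inequality [T, §8] bounds the probability that this restricted minimum deviates by $t$ from its median by $4\exp(-ct^2/n^{13/10})$.

A clipped geodesic between points of the infinite cluster in $Q(0,2n^K)$ uses no edge of weight at least $n^{1/10}$. Indeed, the circuit around such an edge gives a detour of weight $O(n^{1/15})$. If an endpoint lies inside the circuit, it is joined to the circuit by an open path inside it.

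Hence $T=\hat T$ between such points, and geodesics between them are also clipped geodesics. With the tail bound for $T(0^*,x^*)$, this gives
$$|\hat T(x,y)-m(y-x)|\le n^{3/4}\qquad(|x-y|\le4n).$$
Since $T\ge\hat T$, part (a) follows.

Each complete skeleton step has weight at least $cn$, while two skeleton points within distance $2n$ have clipped distance at most $Cn$. These bounds and the last display give (b). The exceptional event contributes negligibly, by the tail bound on geodesic length.

*Part (c).* We use a convex-hull approximation, as in [A]. Let $\mu_n(v)$ be the minimum of $\sum\lambda_im(z_i)$ over decompositions $v=\sum\lambda_iz_i$ with $\lambda_i\ge0$, $z_i\in\mathbb K\cap\mathbb Z^2$ and $|z_i|\le n+1$. Some optimal decomposition has at most two terms, and it satisfies $\sum\lambda_i|z_i|\le C|v|$.

Part (b) and Jensen's inequality give $\mu_n(x)\le m(x)+C|x|n^{-\eta}$ for $|x|\le n^2+1$. Therefore $\mu_n\le\mu_{n^2}+Cn^{-\eta}|\cdot|$. Iterating,
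$$\mu\le\mu_n\le\mu+Cn^{-\eta}|\cdot|.$$
This also shows that $\mu$ is continuous up to the boundary of $\mathbb K$.

Rounding the $\lambda_i$ down gives $m(x)\le\mu_n(x)+Cn$. Take $n\approx|x|^{1/2}$ and decrease $\eta$. ∎

## 3. Reduced costs and corridors

Suppose the Theorem is false. Then there is a linear $f\le\mu$ such that
$$\Gamma=\{x\in\mathbb K:\mu(x)=f(x)\}$$
is a cone spanned by two independent vectors $a,b$, and $\mu\ne\mu_0$ somewhere on $\Gamma$. The function $f-\mu_0$ is concave and nonnegative on $\Gamma$, so
$$\mu>\mu_0\quad\text{in the interior of }\Gamma.\tag{1}$$

Fix independent integer vectors $u_1,u_2$ in the interior of $\Gamma$. **From now on, coordinates and rectangles refer to the basis $u_1,u_2$, and $|\cdot|$ is the maximum norm in this basis.** Take $u_1,u_2$ long enough that lattice steps have norm at most 1. Put $\mathbb L=\mathbb Zu_1+\mathbb Zu_2$, and normalise $|a|=|b|=1$.

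For a path $\pi$ from $x$ to $y$, write $D(\pi)=\tau(\pi)-f(y-x)$. The next lemma is the construction of Damron and Hanson [DH].

**Lemma 3.** *On an extended probability space there is a random function $B:\mathbb Z^2\to\mathbb R$ with $B(0)=0$, whose increments are jointly stationary with the weights, such that:*

(i) *every path $\pi$ from $x$ to $y$ has reduced cost $r(\pi):=D(\pi)+B(y)-B(x)\ge0$;*

(ii) *from every vertex there are arbitrarily long self-avoiding paths with $r=0$;*

(iii) *$\mathbb E[B(x^*)-B(0^*)]=0$, and $B(ku_i)/k\to0$ in probability.*

*Proof.* In (U) put $B_t(x)=T(x,\{f\ge t\})+f(x)-t$. In (D), for integer $t$, let $B_t(x)$ be the least $D(\pi)$ over paths from $x$ to the $t$-th antidiagonal.

We have $\mathbb EB_t(0^*)=o(t)$. The lower bound follows from Lemma 2(a), and the upper bound from travelling in direction $u_1$.

Take $t$ uniform in $[N,2N]$. A lattice translation only shifts $t$ by a constant. So the increments of $B_t$ are asymptotically stationary, and $\mathbb E[B_t(x^*)-B_t(0^*)]\to0$. The reduced edge costs are tight: they lie in $[0,2\tau]$ in (U), and are nonnegative with bounded mean in (D). Take a subsequential limit in law, jointly with the weights. Properties (i) and (ii) pass to the limit.

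For $x\in\mathbb K\cap\mathbb Z^2$ we have
$$B_t(x^*)-B_t(0^*)\ge f(x^*-0^*)-T(0^*,x^*).$$
By Fatou's lemma, $B(x^*)-B(0^*)$ is integrable with mean at most $0$. The same inequality shows that the ergodic limit of $(B((ku_i)^*)-B(0^*))/k$ is at least $f(u_i)-\mu(u_i)=0$. This limit therefore vanishes almost surely. Since the mean increment is additive in $x$ and $B(x^*)-B(x)$ is stationary, (iii) follows. ∎

### Corridors

A *corridor* is a parallelogram with a direction parallel to one pair of sides. The other two sides are its entrance and exit. A path *crosses* it if, as a curve, it contains an arc inside the corridor from entrance to exit. A *crossing* is a minimal self-avoiding path that crosses it. Let $R(P)$ be the least reduced cost of a crossing of $P$.

Suppose two corridors intersect in a parallelogram that separates entrance from exit in both. A crossing of either corridor has a *passage* through the intersection. The passage ends at the first visit to the far side and starts at the preceding last visit to the near side. By planarity, the two passages share a vertex. Passages through well-separated intersections occur in their geometric order.

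Thus crossings can be **chained**: if each corridor in a sequence meets its predecessor before its successor, there is a path that follows a forward piece of each crossing in turn.

### Rings

The *ring corridors* at centre $p$ and scale $W$ are
$$p+[-7W,7W]\times\pm[2W,3W]\quad\text{and}\quad p+\pm[2W,3W]\times[-7W,7W],$$
with directions $u_1$ and $u_2$ respectively. Crossings of these four corridors give two paths from a south-west junction to a north-east junction. We call their union a *ring*.

A ring winds once around $Q(p,W)$. Hence a path starting in $Q(p,W)$ meets the ring before leaving $Q(p,8W)$.

The top corridor at scale $W$ meets the right corridor at scale $2W$. So we can chain from the north-east junction at scale $W$ to the one at scale $2W$. Likewise, we can chain from the south-west junction at scale $2W$ to the one at scale $W$.

### The cost of confinement

Let $R_1(L,W)=R([0,L]\times[0,W])$, with direction $u_1$, and define $R_2$ symmetrically. Put
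$$\delta(W)=\max_{i=1,2}\ \sup_{L\ge W}\ \mathbb ER_i(L,W)/L,$$
where $L,W$ are integers. This is nonincreasing in $W$.

If $P$ is cut into consecutive subcorridors $P_j$ of length at least 2, then
$$\sum_jR(P_j)\le2R(P).\tag{2}$$
By stationarity and the ergodic theorem, it follows that $\delta(W)\le2\theta$ whenever both $R_i(L,W)$ are at most $(\theta+o(1))L$ as $L\to\infty$, either in mean or in probability.

**Lemma 4.** $\delta(W)\le CW^{-\eta}$.

*Proof.* Consider direction $u_1$. Place points at spacing $n=\lfloor cW\rfloor$ along the centre line, and join their starred versions by geodesics. Each geodesic has mean weight $m(nu_1)\le nf(u_1)+Cn^{1-\eta}$. In (D) these geodesics stay in the strip if $c$ is small, and Lemma 3(iii) finishes the proof.

In (U) each stays in the strip except with probability $Ce^{-cW}$. We may assume $\beta\le1$. Let $L_0=W^K$, where $K\ge2+1/\beta$ is an integer.

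A corridor of width $W$ and length $L$ contains $\lceil3/\beta\rceil$ disjoint deterministic crossings with $O(L)$ edges each. Its least crossing weight therefore has $L^2$ norm at most $CL^{1/\beta}$. Using this on the exceptional event, the least crossing weight of $[kL_0,(k+1)L_0+W]\times[0,W]$ has mean at most $L_0(f(u_1)+CW^{-\eta})$.

Join consecutive crossings by a transverse crossing of their overlap square, at mean weight at most $CW^{1/\beta}$. The law of large numbers and Lemma 3(iii) give $R_1(L,W+2)\le(CW^{-\eta}+o(1))L$ in probability. ∎

From now on $W$ is a large power of 2. Define
$$\delta^*(W)=\sup_{j\ge0}2^{j\eta}\delta(2^jW)<\infty,\qquad s(W)=W\delta^*(W).$$
For every power of two $n\ge1$,
$$s(nW)\le n^{1-\eta}s(W).\tag{3}$$
We will show that $s$ decays at most polynomially, and also faster than every power.

## 4. Local potentials

Write $\operatorname{osc}_A$ for the maximum minus the minimum over the vertices of $A$.

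**Lemma 5.** *There are functions $\psi_W:\mathbb Z^2\to\mathbb R$ of the weights, covariant under $W\mathbb L$, such that $\psi_W(x)$ depends only on the weights in $Q(x,17W)$. For all $\Lambda\ge1$, all powers of two $n$, and all $p,q$ with $|p-q|\le nW$,*
$$\mathbb E\operatorname{osc}_{Q(p,\Lambda W)}(B-\psi_W)\le C_\Lambda s(W),\tag{4}$$
$$\mathbb E\max_{Q(p,\Lambda W)}|\psi_{nW}-\psi_W|\le C_\Lambda n^{1-\eta}s(W),\tag{5}$$
$$\mathbb E\operatorname{osc}_{Q(p,\Lambda W)\cup Q(q,\Lambda W)}(B-\psi_W)\le C_\Lambda n^{1-\eta}s(W).\tag{6}$$

*Proof.* Write $Y\approx Y'$ if $\mathbb E|Y-Y'|\le Cs(W)$.

*Step 1: increments of $B$ are almost local.* Fix $p\in W\mathbb L$. Take two copies of the whole system that are conditionally independent given the weights in $Q(p,16W)$. Mark the second with primes. In each copy, choose crossings of least reduced cost for the ring corridors at scales $W$ and $2W$.

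From any $x\in Q(p,W)$, follow a path with $r=0$ to the unprimed ring at scale $W$. Continue to its north-east junction, and then onto the unprimed right crossing at scale $2W$. In the primed copy, proceed symmetrically onto the top crossing at scale $2W$. These last two crossings meet at a vertex $o$, which does not depend on $x$.

We have found two paths from $x$ to $o$ inside $Q(p,15W)$. One has $r\le\rho$ and the other has $r'\le\rho'$, where $\rho,\rho'$ do not depend on $x$ and have mean at most $Cs(W)$.

Put $\Phi=B'-B$. On either path $r'-r=\Phi(o)-\Phi(x)$. Since $r,r'\ge0$,
$$-\rho\le\Phi(o)-\Phi(x)\le\rho',\qquad\text{so}\qquad\operatorname{osc}_{Q(p,W)}\Phi\le\rho+\rho'.$$

Let $c_p(x)$ be a conditional median of $B(x)-B(p)$ given the weights in $Q(p,16W)$. Markov's inequality, applied conditionally on the unprimed copy, gives
$$\max_{x\in Q(p,W)}|B(x)-B(p)-c_p(x)|\le3\,\mathbb E[\rho+\rho'\mid\text{unprimed copy}]\approx0.\tag{7}$$

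*Step 2: a long increment splits into two endpoint terms.* Let $z=(100W,0)$. Summing (7) along the straight route from $0$ to $z$ gives $B(z)-B(0)\approx g_1$, where $g_1$ is a sum of 100 terms $c_p(p+Wu_1)$. The route through $(0,100W)$ and $(100W,100W)$ gives another such sum $g_2\approx g_1$.

Let $V$ be the $16W$-neighbourhood of the second route, so that $g_2$ depends only on the weights in $V$. By Fubini's theorem, we can freeze the weights outside $V$ at deterministic values while keeping $g_1\approx g_2$.

After freezing, each term of $g_1$ depends only on the weights in $Q(0,16W)$, or only on those in $Q(z,16W)$. By stationarity,
$$B(p+z)-B(p)\approx\alpha'_{p+z}-\alpha_p\qquad(p\in W\mathbb L),$$
where $\alpha_p,\alpha'_p$ are covariant functions of the weights in $Q(p,16W)$.

*Step 3: the potential.* Let $e=Wu_i$. Adding increments around the parallelogram $0,e,z+e,z$ gives
$$c_0(e)-\alpha_e+\alpha_0\approx c_z(z+e)-\alpha'_{z+e}+\alpha'_z.$$
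The two sides are independent. By Fubini's theorem there is a constant $\kappa_i$ with
$$B(e)-B(0)-\alpha_e+\alpha_0\approx\kappa_i.$$
The average of $k$ successive translates of the left side tends to $0$ in probability, by Lemma 3(iii). Fatou's lemma gives $|\kappa_i|\le Cs(W)$.

Define $\psi_W(x)=\alpha_p+c_p(x)$ for $x\in p+[0,W)^2$. Then (4) follows from (7) and the last display.

*Step 4: comparing scales.* Put $h=\psi_{2W}-\psi_W$. By (3) and (4), $\max_{Q(0,2W)}|h-h(z)|\approx0$. The variable $h(z)$ is independent of the values of $h$ on $Q(0,2W)$, so it can be replaced by a constant. Subtract this constant from $\psi_{2W}$, successively for each $W$.

Summing over scales and using (3) proves (5). Combining (5) with (4) at scale $nW$ proves (6). ∎

For a path $\pi$ from $x$ to $y$, define its *local cost*
$$X_W(\pi)=D(\pi)+\psi_W(y)-\psi_W(x).$$
This is additive under concatenation and depends only on weights near $\pi$. It can be negative, but
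$$r(\pi)-X_W(\pi)=(B-\psi_W)(y)-(B-\psi_W)(x).\tag{8}$$

## 5. A polynomial lower bound

This is the only place where (1) is used directly.

**Lemma 6.** $s(W)\ge cW^{-3}$.

*Proof.* Let $\sigma$ be a crossing of $[0,3\Lambda W]\times[0,W]$ of least reduced cost. Let $\sigma_0$ be a subpath that is a crossing of the middle third, and let $\Delta$ be its displacement. Fix a large integer $\Lambda\ge20$. By (1) and Lemma 2(a), with probability tending to 1,
$$\tau(\sigma_0)\ge\mu_0(\Delta)+cW.\tag{9}$$

We claim that, for a fixed small $\varepsilon>0$ and with probability tending to 1, one of the following operations applies. Each produces a path with the endpoints of $\sigma$ and weight at most $\tau(\sigma)-2\varepsilon$.

*Resampling.* Suppose an edge of $\sigma_0$ exceeds its essential infimum by at least $3\varepsilon$. Resample it, or in (D) resample its pair. With probability bounded below, the new weight is within $\varepsilon$ of the infimum. In (D), the path does not use the other edge of the pair.

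Such an edge exists by (9) if $\sigma_0$ is a shortest lattice path between its endpoints. This is always so in (D). Such an edge also exists with high probability in (U) when $\tau_{\min}=0$, because edges of weight below $3\varepsilon$ are then subcritical.

*Swapping.* In the remaining case we are in (U), $\tau_{\min}>0$, and $\sigma_0$ contains two opposite steps. A shortest subpath containing two opposite steps consists of one step, a perpendicular straight segment $I$, and the opposite step. Let $I'$ be the segment parallel to $I$ that joins the ends of this subpath.

Swap the weights of $I$ and $I'$. Replace the part of $\sigma$ between its first and last visits to $I'$ by a piece of $I'$. The removed part had weight at least $\tau(I)+2\tau_{\min}$. The new part has weight at most the old $\tau(I)$. The rest of $\sigma$ uses no edge of $I\cup I'$. Taking $\varepsilon\le\tau_{\min}$ proves the claim.

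By (4) and (8), $\mathbb EX_W(\sigma)^+\le Cs(W)$. We may assume that $s(W)$ is small enough that $X_W(\sigma)\le\varepsilon$ with probability at least $3/4$.

There are at most $CW^3$ possible operations. Each preserves the law of the weights, and none changes $\psi_W$ at the endpoints of $\sigma$. So with probability at least $cW^{-3}$, some path with endpoints in $Q(0,4\Lambda W)$ has $X_W\le-\varepsilon$. By (4), (8) and $r\ge0$, this probability is at most $Cs(W)/\varepsilon$. ∎

## 6. Large shortcuts are rare

In this section and the next, write $\ell=2^9W$, $s=s(W)$, $\psi=\psi_W$ and $X=X_W$.

For a corridor $P$, let $Z(P)\ge0$ be the minimum, over crossings, of the largest local cost of a subpath.

A ring corridor of scale between $\ell$ and $2^8\ell$ contains five parallel corridors of width $W$ at spacing $100W$. Their $Z$-values are independent, and have mean at most $Cs$ by (4) and (8). Hence, for such a ring corridor,
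$$\mathbb P(Z(P)>ys)\le Cy^{-5}.\tag{10}$$

For $p\in\ell\mathbb L$, let $O(p)$ be the ring at scale $\ell$ built from crossings that attain $Z$. Let $G(p)$ be the largest value of $X(\sigma)^-$ over self-avoiding paths $\sigma\subset Q(p,200\ell)$ from $O(p)$ to some $O(q)$ with $q\in\ell\mathbb L\cap Q(p,200\ell)$. The variable $G(p)$ depends only on the weights in $Q(p,210\ell)$.

**Lemma 7.** $\int_0^\infty\sqrt{\mathbb P(G(p)>y)}\,dy\le Cs$.

*Proof.* There are boundedly many offsets $q-p$, so we may fix one and restrict $G$ to it. Let $n\ge2^9$ be a power of two. Put
$$y=An^{1-\eta}s,\qquad E_p=\{G(p)>4y\},\qquad\theta=\mathbb P(E_p),$$
where $A$ is a large constant. We show that $\theta<n^{-2}$. Summing over $n$ then proves the lemma.

Suppose $\theta\ge n^{-2}$, and write $\psi'=\psi_{nW}$. We extend a shortcut witnessing $E_p$ in both directions. The extended path comes in through the south-west junctions of rings centred at $p$, at scales $n\ell,\dots,2\ell,\ell$. It follows $O(p)$, the shortcut and $O(q)$. It leaves through the north-east junctions of rings centred at $q$, at scales $\ell,\dots,n\ell$.

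*Inner scales.* At scales up to $\ell_0=2^8\ell$, use crossings that attain $Z$. By (10), there is an event $I_p$ on which the pieces used have total local cost at most $y$, with
$$\mathbb P(I_p^c)\le C(An^{1-\eta})^{-5}\le n^{-2}/4.$$

*Outer scales.* The top corridor at scale $\ell_0$ meets the right corridor at scale $2\ell_0$ in
$$S=q+[4\ell_0,6\ell_0]\times[2\ell_0,3\ell_0].$$
Call a path an *outgoing arm* if:

* it stays within distance 1 of the ring corridors centred at $q$ of scales $2\ell_0,\dots,n\ell$;
* it begins with a crossing of $S$ in direction $u_2$, and ends at a vertex $z$ within distance 1 of $q+[2n\ell,3n\ell]^2$;
* for each vertex $x$ of the initial crossing, the remainder $\pi_x$ of the path satisfies $D(\pi_x)+\psi'(z)-\psi(x)\le y$.

If we chain crossings of least reduced cost, the last expression is at most
$$\sum R(P)+\operatorname{osc}_{Q(q,8n\ell)}(B-\psi')+\max_{Q(q,7\ell_0)}|\psi'-\psi|,$$
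where the sum runs over those ring corridors. By (3), (4) and (5), this has mean at most $Cn^{1-\eta}s$.

Define incoming arms symmetrically. For large $A$, the event $A_p$ that both arms exist has probability at least $3/4$. It depends only on weights outside $Q(p,210\ell)$, so it is independent of $E_p$. Thus
$$\mathbb P(E_p\cap A_p\cap I_p)\ge\theta/2.$$
On this event the extended path has $X_{nW}\le3y-4y=-y$.

Let $p$ range over an $n\times n$ array of spacing $500\ell$. Let $N$ count the points where $E_p\cap A_p\cap I_p$ holds. The events $E_p$ are independent, so
$$\mathbb EN\ge n^2\theta/2,\qquad \mathbb EN^2\le n^2\theta+(n^2\theta)^2\le2(n^2\theta)^2.$$
Hence $\mathbb P(N>0)\ge1/8$.

By (8), $N>0$ forces $\operatorname{osc}_{Q(0,Cn\ell)}(B-\psi')\ge y$. By (3) and (4), this has probability at most $C/A$, which is a contradiction for large $A$. ∎

## 7. Thin corridors at the ends of the flat edge

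The constant in the next lemma does not depend on how thin the corridor is.

**Lemma 8.** *There is $C_0$ with the following property. Let $P\subset Q(0,1)$ be a corridor centred at $0$ with direction $a$ or $b$, and let $\varepsilon\in(0,1)$. Then for all large $W$,*
$$\mathbb P\big(R(\ell P)>C_0s/\varepsilon\big)\le2\varepsilon.$$

*Proof.* Assume the direction is $b$. Let $N=\ell^K$ with $K=\lceil5/\eta\rceil$. Choose a lattice point $x\in\Gamma$ within bounded distance of $N\ell b$, and a geodesic $\gamma$ from $0^*$ to $x^*$. By Lemmas 2(c), 3 and 6,
$$\mathbb E\,r(\gamma)=m(x)-f(x)\le C(N\ell)^{1-\eta}\le Ns.\tag{11}$$

*Step 1: the pieces of $\gamma$ are cheap.* Take the $100\ell$-skeleton $(y_k)$ of $\gamma$. For $k\le J-2$, let $p_k\in\ell\mathbb L$ be nearest to $y_k$. Let $w_k$ be the first vertex of $\gamma$ after $y_k$ that lies on $O(p_k)$. It comes before $y_{k+1}$.

Call the paths $\gamma[w_k,w_{k+1}]$ *pieces*, and let $X_k$ be their local costs. Then $X_k^-\le G(p_k)$.

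By Lemma 2(b), with probability at least $0.9$ the $p_k$ lie in a connected subset of $\ell\mathbb L$ of size $CN$ containing $0$, and each occurs at most $C$ times. On this event, Lemmas 1 and 7 bound $\sum X_k^-$ by a variable of mean at most $CNs$.

By (8), $\sum X_k$ is at most $r(\gamma)$ plus the oscillation of $B-\psi$ between the first and last $w_k$. With high probability these lie within $300\ell$ of $0$ and $x$. Using (6), (11) and Markov's inequality,
$$\mathbb P\Big(\sum_kX_k^+\le C_1Ns\Big)\ge3/4,\tag{12}$$
where $C_1$ does not depend on $P$ or $\varepsilon$.

*Step 2: $\gamma$ is mostly straight.* Fix a small dyadic $\kappa>0$ such that any curve passing along the axis of $P$, within distance $4\kappa$ of it, crosses $P$. Let $\Delta_j$ now denote the steps of the $n$-skeleton of $\gamma$, where $n=\kappa\ell$.

Let $g$ be linear with $g(b)=0<g(a)$. On $\Gamma$ we have $\operatorname{dist}(v,\mathbb R_+b)\le Cg(v)$, and off $\Gamma$ we have $\mu>f$. By compactness, for every $\zeta>0$,
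$$\operatorname{dist}(v,\mathbb R_+b)\le\zeta|v|+Cg(v)+C_\zeta(\mu-f)(v)\qquad(v\in\mathbb K).$$
Sum this over the skeleton. We have $\mathbb E\sum g(\Delta_j)=g(x)=O(1)$. Lemma 2 gives $\mathbb E\sum|\Delta_j|\le C|x|$ and $\mathbb E\sum(\mu-f)(\Delta_j)=o(|x|)$. Therefore
$$\mathbb E\sum_j\operatorname{dist}(\Delta_j,\mathbb R_+b)=o(|x|)\qquad(W\to\infty).\tag{13}$$

Let $M$ be a large constant, chosen below. Divide $\gamma$ into *stretches* of $H=2000(M+1)/\kappa$ consecutive skeleton steps. With high probability there are at least $N/(6000(M+1))$ stretches.

Call a stretch *straight* if each of its steps satisfies $|\Delta_j-nb|\le n/H$. By (13), the expected number of stretches that are not straight is $o(N)$.

*Step 3: straight stretches cannot avoid expensive corridors.* Put $A=C_0/(2\varepsilon)$. Suppose that $\mathbb P(R(\ell P)>2As)>2\varepsilon$ for arbitrarily large $W$.

For $p\in\mathbb L$, let $Y(p)$ be the least local cost of a self-avoiding path in $Q(p,500\ell)$ that crosses $p+\ell P$. By (8),
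$$Y(p)\ge R(p+\ell P)-\operatorname{osc}_{Q(p,500\ell)}(B-\psi).$$
If $C_0$ is large, (4) gives $\mathbb P(Y(p)>As)\ge\varepsilon$ for every $p$.

For $p\in n\mathbb L$ and $1\le i\le M$, let $p^i\in\mathbb L$ be nearest to $p+2000i\ell b$. The variables $Y(p^i)$ are independent. Call $p$ *exceptional* if fewer than $\varepsilon M/2$ of them exceed $As$. This has probability at most $e^{-\varepsilon M/8}$, and these events have range of dependence $CM/\kappa$ in units of $n$.

By Lemmas 1 and 2(b), with probability at least $0.8$, the number of skeleton points whose nearest point of $n\mathbb L$ is exceptional is at most
$$C(M/\kappa)^2e^{-\varepsilon M/16}N/\kappa.$$
Choose $M$ large, and then $W$ large. With probability at least $1/2$, at least $cN/M$ stretches are straight and start at a vertex whose nearest point $p\in n\mathbb L$ is not exceptional. Here $c$ is an absolute constant.

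Such a stretch crosses every $p^i+\ell P$. Each crossing has diameter at most $3\ell$, so it lies in two consecutive pieces. These pieces lie in $Q(p^i,500\ell)$, and so their local costs sum to at least $Y(p^i)$. They also lie within the stretch, and different $i$ use different pieces. Hence, with probability at least $1/2$,
$$\sum_kX_k^+\ge\frac{cN}{M}\cdot\frac{\varepsilon M}{2}\cdot As=\frac{cC_0}{4}Ns.$$
This contradicts (12) when $C_0>4C_1/c$. ∎

**Lemma 9.** *For every corridor $P$ with direction in $\Gamma$, we have $R(wP)/s(w)\to0$ in probability as $w\to\infty$ through powers of 2.*

*Proof.* First let the direction be $a$ or $b$. Suppose that $\mathbb P(R(wP)>\varepsilon s(w))\ge\varepsilon$ for infinitely many $w$.

Fix a large power of two $n$ and put $W=nw$. Choose a thin centred corridor $P'\subset Q(0,1)$, independent of $w$, such that any crossing of $\ell P'$ crosses $cn$ prescribed, well-separated lattice translates of $wP$. Here $c$ depends only on $P$.

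With probability at least $\varepsilon/2$, at least a fraction $\varepsilon/2$ of these translates cost more than $\varepsilon s(w)$. On this event, by (3),
$$R(\ell P')\ge\tfrac12c\varepsilon^2n\,s(w)\ge\tfrac12c\varepsilon^2n^\eta s(W).$$
For large $n$ this contradicts Lemma 8, applied with $\varepsilon/8$ in place of $\varepsilon$.

A corridor with direction in the interior of $\Gamma$ can be crossed by chaining a fixed finite zigzag of thin corridors with directions $a$ and $b$. The general case follows. ∎

## 8. Contraction

It remains to turn convergence in probability into a bound on means.

**Lemma 10.** $\delta(256w)/\delta^*(w)\to0$ *as $w\to\infty$ through powers of 2.*

*Proof.* We treat direction $u_1$; the other direction is symmetric. Write $s=s(w)$ and $X=X_w$, and measure coordinates in units of $w$. Fix a large power of two $n$.

Block $k$ is $[kn,(k+1)n]\times[0,256]$. Let $V_k$ be the oscillation of $B-\psi_w$ over the union of the boxes of radius 256 centred at $(kn,0)$ and $((k+1)n,0)$. By (6),
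$$\mathbb EV_k\le Cn^{1-\eta}s.$$

*Bridges.* The two *gates* of block $k$ are
$$[kn+2,kn+3]\times[40,160]\quad\text{and}\quad[(k+1)n-3,(k+1)n-2]\times[40,160],$$
both with direction $u_2$. A *bridge* is a path in the block that begins with a crossing of the first gate and ends with a crossing of the second.

We can build a bridge by chaining three corridors. Two are the gates, extended to heights $[10,200]$. The third has width 1 and descends across the block from height 180 to height 20. For large $n$ its direction lies in $\Gamma$, because $u_1$ is interior to $\Gamma$. By Lemma 9, the least reduced cost of a bridge is $o(s)$ in probability.

Call a block *good* if it has a bridge with $X\le n^{1-\eta/2}s$. By (8), the probability $\theta$ that a block is bad satisfies
$$\theta\le Cn^{-\eta/2}+o(1)\qquad(w\to\infty).$$
Goodness depends only on weights near the block, so $j$ given consecutive blocks are all bad with probability at most $\theta^{j/2}$. A good block has a bridge with $r\le n^{1-\eta/2}s+V_k$.

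*Links.* Let $k<k'$ be successive good blocks, with $j=k'-k-1$ bad blocks between them. Their bridges can be linked by a crossing of either of the corridors
$$[(k+1)n-5,\,k'n+5]\times[50,51],\qquad[(k+1)n-5,\,k'n+5]\times[150,151].$$
Links with $j=0$ contribute mean reduced cost at most $10s$ per block.

Now fix deterministic $k,k'$ with $j\ge1$. Let $Y_1,Y_2$ be the positive parts of the least local costs of crossings of these two corridors. They are independent. By (8) and the definition of $\delta$, each has mean at most $Cjns$. Thus
$$\mathbb P(Y_1\wedge Y_2>y)\le(Cjns/y)^2.$$
Integrating this tail bound gives
$$\mathbb E\big[(Y_1\wedge Y_2)\,\mathbf 1\{\text{the }j\text{ blocks are bad}\}\big]\le Cjns\,\theta^{j/4}.$$
By (8), the cheaper link has reduced cost at most $Y_1\wedge Y_2+\sum_{k<i<k'}V_i$.

*Total cost.* Chaining all bridges and links gives a bi-infinite path in the strip of width $256w$. The pieces used have mean reduced cost per block at most
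$$ns\Big(n^{-\eta/2}+Cn^{-\eta}+C\sum_{j\ge1}j\theta^{j/4}\Big).$$
The pieces covering the two ends of a long interval have bounded mean cost, by the same estimates. A block has length $nw$, so the remark after (2) gives
$$\limsup_{w\to\infty}\frac{\delta(256w)}{\delta^*(w)}\le Cn^{-\eta/8}.$$
Let $n\to\infty$. ∎

**Proof of the Theorem.** Put $\varepsilon=256^{-5}$. By Lemma 10, for all large $w$,
$$\delta^*(256w)=\sup_{j\ge0}2^{j\eta}\delta(256\cdot2^jw)\le\varepsilon\sup_{j\ge0}2^{j\eta}\delta^*(2^jw)=\varepsilon\,\delta^*(w).$$
Along $w=256^kw_0$ we therefore have $\delta^*(w)\le Cw^{-5}$, and so $s(w)\le Cw^{-4}$. This contradicts Lemma 6. Hence $\mu=\mu_0$ on $\Gamma$. ∎
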